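\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbD}{{\mathbb{D}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\veps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{definition}{Definition}

\begin{document}
\title[An Effective Rakhmanov Theorem]{An Effective Rakhmanov Theorem for Arbitrary Measures
and the Derivatives of OPUC}
\author{Claude}
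\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Verblunsky coefficients of every measure on the unit circle obey
$\abs{\alpha_{n-1}}^2\le C(1-\int d\mu/w_n)$, where $w_n$ is $\mu$ averaged against
$\frac n2e^{-n\abs\theta}$ and $C$ is absolute. The same quantity bounds the joint error in the
asymptotics of $\abs{\varphi_n}$ and $\varphi_n'/\varphi_n$ from above and below, with optimal
exponents. This makes the theorems of Rakhmanov and of M\'at\'e, Nevai, and Totik effective and
extends them to singular measures. We then characterize all measures with
$z\varphi_n'/(n\varphi_n)\to1$ in measure, and all doubling measures with
$\norm{\varphi_n'}/n\to1$. The latter have Szeg\H{o} asymptotics, even when they are singular.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Most theorems that pass from a measure to the asymptotics of its orthogonal polynomials on the unit
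circle (OPUC) rest on a hypothesis about the absolutely continuous part. Let $dm=d\theta/2\pi$, and
let $d\mu=w\,dm+d\mu_{\rm s}$ be a finite positive measure on $\partial\bbD$ which is nontrivial,
that is, of infinite support. In the notation of \cite{OPUC}, $\varphi_n$ are its orthonormal
polynomials, $\varphi_n^*$ their reflections, and $\alpha_n$ its Verblunsky coefficients. Put
\[
K_{n-1}=\sum_{j=0}^{n-1}\abs{\varphi_j}^2,\qquad f_n=\frac{K_{n-1}}{n\abs{\varphi_n}^2}.
\]
If $w>0$ a.e., then
\begin{equation}\label{1.1}
\alpha_n\to0,\qquad \int\bigl|\abs{\varphi_n}^2w-1\bigr|\,dm\to0,\qquad \int\abs{f_n-1}\,dm\to0.
\end{equation}
These are the theorems of Rakhmanov \cite{Rak}, M\'at\'e--Nevai--Totik \cite{MNT87}, and
Golinskii--Khrushchev \cite{GK}. They come with no rate. They also say nothing about singular
measures, although many singular measures with $\alpha_n\to0$ have been constructed
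\cite{Kh2,Lub91,Tot}.

Mart\'{\i}nez-Finkelshtein and Simon \cite{MFS} studied a stronger property. With $\norm{\cdot}$ the
$L^2(d\mu)$ norm, they call $\mu$ \emph{normal} if $\norm{\varphi_n'}/n\to1$. Their identities give
\begin{equation}\label{1.2}
\biggl\|\frac{\varphi_n'}{n}\biggr\|^2-1=\biggl\|\frac{(\varphi_n^*)'}{n}\biggr\|^2
=\int\biggl|\frac{z\varphi_n'}{n\varphi_n}-1\biggr|^2dm,
\end{equation}
so we will call $\mu$ \emph{weakly normal} if $z\varphi_n'/(n\varphi_n)\to1$ in measure (always with
respect to $m$). They showed that normality implies $\alpha_n\to0$, and that some purely singular
measures are normal. Thus positivity of $w$ cannot be the real reason for \eqref{1.1}. Our purpose
is to find the quantity that is.

\begin{definition}
Extend $\mu$ periodically to $\bbR$. For $t>0$, let
\begin{equation}\label{1.3}
w_t(\theta)=\pi t\int_\bbR e^{-t\abs{\theta-x}}\,d\mu(x),\qquad
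\delta(t)=\delta(t;\mu)=1-\int_{\partial\bbD}\frac{d\mu}{w_t}.
\end{equation}
We say that $\mu$ is \emph{flat} if $\delta(t)\to0$ as $t\to\infty$.
\end{definition}

So $w_t$ is the density of $\mu$ at scale $1/t$. We will see that $0\le\delta(t)\le1$. Our main result
compares $\delta(n)$ with the error
\begin{equation}\label{1.4}
\Delta_n=\int\min\biggl\{1,\ \biggl|\frac{z\varphi_n'}{n\varphi_n}-1\biggr|^2
+\bigl(\abs{\varphi_n}^2w_n-1\bigr)^2\biggr\}\,dm.
\end{equation}

\begin{theorem}\label{T1.1}
There is an absolute constant $C$ so that, for every nontrivial $\mu$ and every $n\ge1$,
\begin{equation}\label{1.5}
\abs{\alpha_{n-1}}^2\le\biggl(\int\abs{f_n-1}\,dm\biggr)^2\le C\delta(n)
\end{equation}
and
\begin{equation}\label{1.6}
C^{-1}\delta(n)^2\le\Delta_n\le C\delta(n).
\end{equation}
In particular, $\Delta_n\to0$ if and only if $\mu$ is flat, and then $\alpha_n\to0$.
\end{theorem}

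\begin{remarks}
1. By Lebesgue's differentiation theorem, $w_t\to w$ a.e., so Fatou's lemma gives
$\limsup\delta(t)\le m(\{w=0\})$. Hence $w>0$ a.e.\ implies flatness, and all of \eqref{1.1} follows
(for the second limit, use $\int\abs{\varphi_n}^2w\,dm\le1$). Section~\ref{s6} gives a condition for
flatness that singular measures can obey.

\smallskip
2. The powers of $\delta(n)$ in \eqref{1.5} and \eqref{1.6} are optimal; see Example~\ref{E4.2}.
Since $C$ is absolute, $\mu$ may vary with $n$.

\smallskip
3. If $\mu$ is the even measure obtained by the Szeg\H{o} mapping from a measure on $[-2,2]$, the
Geronimus relations \cite[Sect.~13.1]{OPUC} and Lemma~\ref{L2.1}(b) turn \eqref{1.5} into the bound
$\abs{a_{n+1}-1}+\abs{b_{n+1}}\le C\delta(2n+2)^{1/2}$, $n\ge1$, for its Jacobi parameters.
\end{remarks}

One also gets Christoffel function asymptotics and clock spacing.

\begin{corollary}\label{C1.2}
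Let $\abs\lambda=1$, let $\theta_1<\dots<\theta_n<\theta_{n+1}=\theta_1+2\pi$ be the arguments of the
zeros of $\varphi_n-\lambda\varphi_n^*$. Then
\begin{gather*}
\int\min\Bigl\{1,\Bigl(\frac{w_nK_{n-1}}n-1\Bigr)^2\Bigr\}\,dm\le C\delta(n),\\
\sum_{j=1}^n\Bigl|\theta_{j+1}-\theta_j-\frac{2\pi}n\Bigr|\le C\delta(n)^{1/2}.
\end{gather*}
\end{corollary}

Up to factors of small degree, flatness is the same as weak normality.

\begin{theorem}\label{T1.3}
A nontrivial measure $\mu$ is weakly normal if and only if there are nonzero polynomials $Q_n$ of
degree $o(n)$ with $\delta(n;\abs{Q_n}^2\mu)\to0$.
\end{theorem}

For normality itself, the relevant extra hypothesis is \emph{Bernstein's inequality}: for some
$B\ge1$ and all $n$,
\begin{equation}\label{1.7}
\norm{P'}\le Bn\norm P\qquad\text{whenever }\deg P\le n.
\end{equation}

\begin{theorem}\label{T1.4}
Every normal measure is flat, and every flat measure is weakly normal. If \eqref{1.7} holds, the
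three properties are equivalent, and they imply that for every $j\ge1$,
\begin{equation}\label{1.8}
\norm{n^{-j}z^j\varphi_n^{(j)}-\varphi_n}\to0.
\end{equation}
\end{theorem}

Whether higher derivatives follow the first was left open in \cite{MFS}; \eqref{1.8} settles this
under \eqref{1.7}. Recall that $\mu$ is \emph{doubling} if $\mu(2I)\le L\mu(I)$ for some $L$ and all
intervals $I$. Such measures obey \eqref{1.7} \cite{MT}, as do certain nondoubling weights \cite{BT}.
For doubling measures, the criterion takes a simple form. Let
\begin{equation}\label{1.9}
r_s(\theta)=\frac{\mu((\theta,\theta+s))}{\mu((\theta-s,\theta))}.
\end{equation}

\begin{theorem}\label{T1.5}
A doubling probability measure is normal if and only if $r_s\to1$ in measure as $s\downarrow0$. In
that case, if $D_n$ is the Szeg\H{o} function of $w_n$,
\begin{equation}\label{1.10}
\norm{D_n\varphi_n^*-1}_{H^2}\to0,\qquad
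\frac{\prod_{j=0}^{n-1}(1-\abs{\alpha_j}^2)}{\exp\int\log w_n\,dm}\to1.
\end{equation}
\end{theorem}

\begin{remarks}
1. There are singular measures with $r_s\to1$ uniformly \cite{Car67}. For them, \eqref{1.10} is a
Szeg\H{o} theorem in which both the numerator and the denominator tend to zero.

\smallskip
2. By Theorem~\ref{T1.4}, every doubling measure with $w>0$ a.e.\ is normal. This covers all
$A_\infty$ weights, and so the Baxter weights and the weights with algebraic singularities treated
in \cite{MFS}.

\smallskip
3. One cannot drop \eqref{1.7}, and we do not characterize normality without it. There is a
$C^\infty$ Szeg\H{o} weight for which $\norm{\varphi_n'}$ is not polynomially bounded. This shows
that \cite[Thm.~5.1]{MFS} needs an additional hypothesis.
\end{remarks}

We mention the closest earlier work. In the Szeg\H{o} class, the entropy function of
Bessonov--Denisov \cite{BD} gives quantitative pointwise information; see also Bessonov--Nicolau
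\cite{BN}. That function is infinite outside the Szeg\H{o} class. On the real line, Lubinsky
\cite{Lub12} proved universality in measure on the set where the weight is positive, and
Eichinger--Luki\'c--Woracek \cite{ELW} characterized universality at a point by tangent measures,
which allows singular measures. Those results are qualitative, their scale is set by the CD kernel
itself, and they do not concern the recursion coefficients. We know of no earlier bound like
\eqref{1.5} for general measures.

Section~\ref{s2} collects facts about $\delta$ and about logarithmic derivatives. Section~\ref{s3}
treats weights that vary slowly at scale $1/n$, where normality comes from an integration by parts.
In Section~\ref{s4}, we compare an arbitrary measure with such a weight and prove Theorem~\ref{T1.1}.
Section~\ref{s5} proves Theorems~\ref{T1.3} and \ref{T1.4}, Section~\ref{s6} proves
Theorem~\ref{T1.5}, and Section~\ref{s7} has the counterexample.

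\section{Generalities}\label{s2}

We write $\partial=d/d\theta$, keep the prime for $d/dz$, and use $\norm\cdot_p$ for the $L^p(dm)$
norm. Through Section~\ref{s4}, the constants $c,C>0$ are absolute unless we show their arguments.
For $\Psi\in L^1(\bbR)$, let $\Psi*\mu(\theta)=2\pi\int_\bbR\Psi(\theta-x)\,d\mu(x)$, so that
$\Psi*m=\int_\bbR\Psi$. A function $g$ is identified with $g\,dm$.

We have $w_t=e_t*\mu$ with $e_t(x)=\frac t2e^{-t\abs x}$. Since $\abs{\partial e_t}=te_t$, the
function $w_t$ is positive and Lipschitz, and
\[
p_t=\partial\log w_t\quad\text{obeys}\quad\abs{p_t}\le t.
\]
Moreover, $w_t-t^{-2}\partial^2w_t=\mu$ as distributions. So, for Lipschitz $\psi$,
\begin{align}
\int\psi\,d\mu&=\int(\psi w_t+t^{-2}\,\partial\psi\,\partial w_t)\,dm,\label{2.1}\\
\int\psi\,\frac{d\mu}{w_t}&=\int\psi\,dm+t^{-2}\int(p_t\,\partial\psi-p_t^2\psi)\,dm,\label{2.2}
\end{align}
where \eqref{2.2} is \eqref{2.1} for $\psi/w_t$.

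\begin{lemma}\label{L2.1}
{\rm(a)} $\delta(t)=t^{-2}\norm{p_t}_2^2$.

{\rm(b)} $t^2\delta(t)$ is nondecreasing in $t$.

{\rm(c)} If $s\le t/2$, then $\norm{w_t/w_s-1}_2\le2(t/s)\,\delta(s)^{1/2}$.
\end{lemma}

\begin{proof}
(a) Take $\psi=1$ in \eqref{2.2}.

(b) Let $q_\pm(\theta)=w_t(\theta)^{-1}\int_0^\infty te^{-tx}w_t(\theta\pm x)\,dx$. The Fourier
transform of $e_t$ is $(1+\xi^2/t^2)^{-1}$, so $t\frac{d}{dt}w_t=2(w_t-e_t*w_t)$. That is,
$t\frac d{dt}\log w_t=2-q_+-q_-$. From $\partial(q_\pm w_t)=\pm t(q_\pm-1)w_t$, we get
$p_t=\pm t(1-1/q_\pm)-\partial q_\pm/q_\pm$. Since $(1-1/q_\pm)\,\partial q_\pm$ has integral zero,
\[
\frac t2\,\frac d{dt}\norm{p_t}_2^2=-\sum_\pm\int p_t\,\partial q_\pm\,dm
=\sum_\pm\int\frac{(\partial q_\pm)^2}{q_\pm}\,dm\ge0.
\]

(c) Subtracting $w_s=e_t*(w_s-t^{-2}\partial^2w_s)$ from $w_t=e_t*(w_s-s^{-2}\partial^2w_s)$ gives
$w_t-w_s=(t^{-2}-s^{-2})\,\partial e_t*(p_sw_s)$. As $w_s(\theta-x)\le e^{s\abs x}w_s(\theta)$,
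\[
\abs{w_t/w_s-1}\le ts^{-2}\,(e_te^{s\abs\cdot})*\abs{p_s}.
\]
The kernel has integral $t/(t-s)\le2$, so (c) follows from (a).
\end{proof}

Now let
\[
X_n=\frac{z(\varphi_n^*)'}{\varphi_n^*},\qquad b_n=\frac{\varphi_n}{\varphi_n^*},\qquad
\tau_n=\int(\sqrt{f_n}-1)^2\,dm.
\]
The function $X_n$ is analytic near $\overline\bbD$ and vanishes at $0$, and $b_n$ is a Blaschke
product of degree $n$. On $\partial\bbD$, we have $\varphi_n=z^n\overline{\varphi_n^*}$, so
\begin{equation}\label{2.3}
\frac{z\varphi_n'}{\varphi_n}=n-\overline{X_n},\qquad \partial\log\abs{\varphi_n}^2=-2\Imag X_n.
\end{equation}
The CD formula gives (see \cite{GK} or \cite[Sect.~2]{MFS})
\begin{equation}\label{2.4}
nf_n=\frac{zb_n'}{b_n}=n-2\Real X_n=\sum_{\varphi_n(\zeta)=0}\frac{1-\abs\zeta^2}{\abs{z-\zeta}^2}.
\end{equation}
In particular, $\int f_n\,dm=1$ and $\tau_n=2-2\int\sqrt{f_n}\,dm$. Also, $\int b_nf_n\,dm=0$, while
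$\int b_n\,dm=b_n(0)=-\bar\alpha_{n-1}$. With the Schwarz inequality, this yields
\begin{equation}\label{2.5}
\abs{\alpha_{n-1}}\le\norm{f_n-1}_1\le2\tau_n^{1/2}.
\end{equation}
We will also use the Bernstein--Szeg\H{o} approximation \cite[Thm.~1.7.8]{OPUC}: $d\mu$ and
$\abs{\varphi_n}^{-2}dm$ agree on trigonometric polynomials of degree at most $n$.

Part (b) of the next lemma is a piece of Khrushchev's formula \cite{Kh1}.

\begin{lemma}\label{L2.2}
Let $h>0$ be Lipschitz with $\int h\,dm=1$. Let
\[
F(z)=\int\frac{\zeta+z}{\zeta-z}\,h(\zeta)\,dm(\zeta),\qquad\omega=\frac{F-1}{F+1}.
\]

{\rm(a)} $\norm{\sqrt h-1}_2^2\le5\norm\omega_2^2$.

{\rm(b)} If $h=\abs{\varphi_n}^2W$, where $\varphi_n$ is the $n$th orthonormal polynomial of $W\,dm$,
then $\omega/b_n$ is analytic and bounded by $1$ in $\bbD$.
\end{lemma}

\begin{proof}
(a) We have $\abs\omega<1$ and $h=(1-\abs\omega^2)/\abs{1-\omega}^2$. Using $y^{-1/2}\ge(3-y)/2$,
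\[
\sqrt h\ge(1-\abs\omega^2)\bigl(1+\Real\omega-\tfrac12\abs\omega^2\bigr)
\ge1+\Real\omega-\tfrac52\abs\omega^2.
\]
Integrate and use $\omega(0)=0$.

(b) Since $(\varphi_n(\zeta)-\varphi_n(z))/(\zeta-z)$ is orthogonal to $\varphi_n$,
\[
F(z)-1=2z\varphi_n(z)\int\frac{\overline{\varphi_n(\zeta)}\,W(\zeta)}{\zeta-z}\,dm(\zeta).
\]
So $b_n$ divides $\omega$, and the bound is the maximum principle.
\end{proof}

For $h=f_n$, we have $F=1-2X_n/n$ and $\abs\omega\le\min\{1,2\abs{X_n}/n\}$. Hence
\begin{equation}\label{2.6}
\tau_n\le20\int\min\{1,\abs{X_n/n}^2\}\,dm\le20\Delta_n.
\end{equation}
Conversely, $\tau_n$ controls $X_n$, as well as the set where $X_n$ varies rapidly.

\begin{lemma}\label{L2.3}
Let $Q$ be a polynomial of degree $k\ge0$ with all zeros in $\overline\bbD$. On $\partial\bbD$, let
\[
Y=\abs{X_n}+\Bigl|\frac{Q'}Q\Bigr|,\qquad
Z=\Bigl(\sum_{(\varphi_nQ)(\zeta)=0}\abs{z-\zeta}^{-2}\Bigr)^{1/2},\qquad M=Y+Z,
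\]
with zeros counted by multiplicity. Then $\abs{\partial Y}\le M^2$ and $\abs{\partial M}\le2M^2$ a.e.
For $\Lambda\ge20$,
\begin{align}
\int\min\{Y,\Lambda n\}^2\,dm&\le C\Lambda n^2(\tau_n+k/n),\label{2.7}\\
m(\{M>\Lambda n\})&\le C\Lambda^{-1}(\tau_n+k/n).\label{2.8}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{2.3}, $\overline{X_n}=-\sum\zeta/(z-\zeta)$, summed over the zeros of $\varphi_n$. So
$\abs{\partial Y}\le Z^2$. Also, $\abs{\partial(Z^2)}\le2\sum\abs{z-\zeta}^{-3}\le2Z^3$, so
$\abs{\partial Z}\le Z^2$. This proves the first claim.

We use Kolmogorov's weak type inequality \cite[Ch.~III]{Gar} twice. By \eqref{2.4}, $X_n/n$ is the
Riesz projection of $1-f_n$. Note that
\begin{equation}\label{2.9}
\int_{f_n\le4}(f_n-1)^2\,dm\le9\tau_n,\qquad\int_{f_n>4}f_n\,dm\le4\tau_n.
\end{equation}
Hence $X_n/n=u+v$, where $\norm u_2^2\le9\tau_n$ and $m(\{\abs v>\lambda\})\le C\tau_n/\lambda$. Next,
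$\abs{Q'/Q}$ is the modulus of $\sum_{Q(\zeta)=0}(1-\bar\zeta z)^{-1}$. This function has nonnegative
real part in $\bbD$ and equals $k$ at $0$, so $m(\{\abs{Q'/Q}>\lambda\})\le Ck/\lambda$. Integrating
the distribution functions gives \eqref{2.7}.

For \eqref{2.8}, call a zero $\zeta$ of $\varphi_n$ \emph{near} if $1-\abs\zeta\le1/(10n)$, and
\emph{far} otherwise. On the arc $\abs{\theta-\arg\zeta}\le1-\abs\zeta$, the term of a near zero in
\eqref{2.4} is at least $1/(2-2\abs\zeta)\ge5n$. So this arc lies in $\{f_n>4\}$, and the term has
integral at least $1/2\pi$ over it. By \eqref{2.9}, there are at most $Cn\tau_n$ near zeros.

Write $Z^2=Z_1^2+Z_2^2$, where $Z_1^2$ is the sum over the far zeros. By \eqref{2.4},
$Z_1^2\le10n^2f_n$. Thus $Z_1>\Lambda n/3$ implies $f_n>\Lambda^2/90>4$, and this happens on a set of
measure at most $C\tau_n/\Lambda^2$. The sum $Z_2^2$ has at most $Cn\tau_n+k$ terms, so
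\[
m(\{Z_2>\lambda\})\le\sum\int\min\{1,\lambda^{-2}\abs{z-\zeta}^{-2}\}\,dm\le\frac{C(n\tau_n+k)}\lambda.
\]
Take $\lambda=\Lambda n/3$, and bound $m(\{Y>\Lambda n/3\})$ by \eqref{2.7}.
\end{proof}

By \eqref{2.3}, \eqref{2.6}, and \eqref{2.7},
\begin{equation}\label{2.10}
\mu\text{ is weakly normal}\iff\tau_n\to0.
\end{equation}

\begin{lemma}\label{L2.4}
For $0<\veps\le1\le R$, let $\Omega_n(\veps,R)$ be the set of points within distance $R/n$ of
$\{\abs{X_n}>\veps n\}$. Then $m(\Omega_n(\veps,R))\le C(\veps,R)\tau_n$.
\end{lemma}

\begin{proof}
Take $Q=1$ in Lemma~\ref{L2.3} and put $\gamma=\veps/3200$. Suppose that $\abs{X_n(x)}>\veps n$,
$\abs{y-x}\le\gamma/n$, and $M(y)\le20n$. Since $1/M$ has Lipschitz constant $2$, we have $M\le40n$
between $x$ and $y$, and so $\abs{X_n(y)}\ge\veps n/2$. Thus the $\gamma/n$-neighborhood of
$\{\abs{X_n}>\veps n\}$ lies in $\{M>20n\}\cup\{\abs{X_n}\ge\veps n/2\}$, which has measure at most
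$C(\veps)\tau_n$. Each component of this neighborhood has length at least $2\gamma/n$. So enlarging
the radius to $R/n$ multiplies the measure by at most $1+R/\gamma$.
\end{proof}

\section{Slowly Varying Weights}\label{s3}

\begin{proposition}\label{P3.1}
There is an absolute constant $\eta\in(0,\frac12]$ with the following property. Let $d\mu=W\,dm$,
where $W$ is positive and Lipschitz and $p=\partial\log W$ obeys $\abs p\le\eta n$. Let
$H=WK_{n-1}/n$. Then
\begin{equation}\label{3.1}
\norm{\sqrt H-1}_2^2\le\frac C{n^2}\norm p_2^2,\qquad
\frac1n\int\abs{\partial K_{n-1}}\,\abs{\partial W}\,dm\le C\norm p_2^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $h_j=\abs{\varphi_j}^2W$ and $P=\partial\varphi_j^*$. Since $\partial P$ lies in the span of
$z,\dots,z^j$, it is orthogonal to $\varphi_j^*$. So $\int\partial(\varphi_j^*\bar PW)\,dm=0$ says that
$\norm P^2=-\int\varphi_j^*\bar PpW\,dm$. By the Bernstein--Szeg\H{o} approximation and the Schwarz
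inequality,
\begin{equation}\label{3.2}
\int\abs{X_j}^2\,dm=\int\abs{X_j}^2h_j\,dm=\norm P^2\le\int p^2h_j\,dm.
\end{equation}
Put $h=h_n$ and $A=n^{-2}\int p^2h\,dm$. We have $\partial h=h(p-2\Imag X_n)$ and
$\norm{f_n-1}_2^2=2\norm{X_n/n}_2^2$. Thus \eqref{3.2} gives
\begin{equation}\label{3.3}
\tau_n\le2A,\qquad\int\frac{(\partial h)^2}h\,dm\le9n^2A.
\end{equation}

We claim that
\begin{equation}\label{3.4}
\norm{\sqrt h-1}_2^2\le CA.
\end{equation}
Let $F$ and $\omega$ be as in Lemma~\ref{L2.2}. Since $h$ is Lipschitz, $F'$ and $\omega'$ lie in $H^2$.
We estimate the Dirichlet integral
\[
I=\int\bar\omega\,z\omega'\,dm=\frac1\pi\iint_\bbD\abs{\omega'}^2
=\frac1\pi\iint_\bbD\frac{4\abs{F'}^2}{\abs{1+F}^4}
\]
in two ways. First, $\omega=b_ng$ with $g$ analytic. As in Carleson's formula \cite{Car60},
\begin{equation}\label{3.5}
I=\int\abs g^2\,\frac{zb_n'}{b_n}\,dm+\int\bar g\,zg'\,dm\ge n\int f_n\abs\omega^2\,dm.
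\end{equation}
Second, for $x\ge0$, let $\Gamma(x+iy)=\int_0^y4((1+x)^2+s^2)^{-2}\,ds$. Stokes' theorem on
$\abs z<r$, with $r\uparrow1$, gives $I=-2\int\Gamma(F)\,\partial h\,dm$. Now
\[
\abs{\Gamma(x+iy)}\le\frac4{1+x}\int_0^{\abs y}\frac{ds}{((1+x)^2+s^2)^{3/2}}
=\frac{4\abs y}{(1+x)^3\abs{1+x+iy}}.
\]
As $\abs{\Imag F}\le\abs{F-1}$, we get $\abs{\Gamma(F)}\le4\abs\omega(1+h)^{-3}\le2\abs\omega h^{-1/2}$.
By \eqref{3.3}, $I\le12nA^{1/2}\norm\omega_2$. Since $1\le2f_n+2(\sqrt{f_n}-1)^2$ and
$\abs\omega\le1$, \eqref{3.5} now gives
\[
\norm\omega_2^2\le24A^{1/2}\norm\omega_2+4A.
\]
So $\norm\omega_2\le25A^{1/2}$, and Lemma~\ref{L2.2}(a) proves \eqref{3.4}.

From $h\le2+2(\sqrt h-1)^2$ and \eqref{3.4}, we have $A\le2n^{-2}\norm p_2^2+2C\eta^2A$. Fix $\eta$ so
small that this implies $A\le4n^{-2}\norm p_2^2$. We have $H=hf_n$ and
$\abs{\sqrt{f_n}-1}\le\abs{f_n-1}\le2\abs{X_n}/n$. So, by \eqref{3.2},
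\[
\norm{\sqrt H-1}_2\le2A^{1/2}+\norm{\sqrt h-1}_2\le CA^{1/2}.
\]
This is the first inequality in \eqref{3.1}. It implies that
\[
\int p^2H\,dm\le2\norm p_2^2+2n^2\norm{\sqrt H-1}_2^2\le C\norm p_2^2.
\]
Finally, by \eqref{2.3}, the Schwarz inequality, and \eqref{3.2},
\[
\frac1n\int\abs{\partial K_{n-1}}\,\abs{\partial W}\,dm
\le\frac2n\sum_{j=0}^{n-1}\int\abs{X_j}\,\abs p\,h_j\,dm\le2\int p^2H\,dm.\qedhere
\]
\end{proof}

\section{Arbitrary Measures}\label{s4}

We will prove a stronger form of \eqref{1.5}, which is needed for Theorem~\ref{T1.3}.

\begin{theorem}\label{T4.1}
For every nontrivial $\mu$ and every nonzero polynomial $Q$ of degree $k$,
\begin{equation}\label{4.1}
\tau_n\le C\bigl(\delta(n;\abs Q^2\mu)+k/n\bigr).
\end{equation}
\end{theorem}

The $L^2(d\mu)$ and $L^2(w_t\,dm)$ norms need not be comparable on polynomials of degree $n$. We
therefore prove two one-sided integral bounds and play them against each other, as in the proof of
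Rakhmanov's theorem in \cite{MNT85}. The error in the second bound involves $\tau_n$, but with a
coefficient small enough to be absorbed.

\begin{proof}
Since $\tau_n\le2$, we can suppose that $k\le n/2$. Reflecting zeros in the circle does not change
$\abs Q$ there, up to a constant, so we can suppose that all zeros of $Q$ lie in $\overline\bbD$. Put
\begin{gather*}
\mu_1=\abs Q^2\mu,\qquad N=n-k,\qquad t=\eta N,\qquad W=e_t*\mu_1,\qquad p=\partial\log W,\\
\delta=\delta(t;\mu_1),\qquad E=\tau_n+\delta+k/n,\qquad h=\abs{\varphi_n}^2W/\abs Q^2.
\end{gather*}
By Lemma~\ref{L2.1}, $\norm p_2^2=t^2\delta$ and $\delta\le C\delta(n;\mu_1)$. Let $\tilde K(z,\zeta)$
be the reproducing kernel for polynomials of degree less than $N$ in $L^2(W\,dm)$. Let $\tilde K$ be
its diagonal and $H=W\tilde K/N$. Proposition~\ref{P3.1} applies with $N$ in place of $n$. Together
with \eqref{2.1}, it gives
\begin{equation}\label{4.2}
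\norm{\sqrt H-1}_2^2\le C\delta,\qquad\int\tilde K\,d\mu_1\le N(1+C\delta).
\end{equation}

\smallskip
\emph{Step 1: $f_nh$ is not small.} Polynomials of degree less than $n$ obey
$\abs{P(\zeta)}^2\le K_{n-1}(\zeta)\norm P^2$. For $P=Q\tilde K(\cdot,\zeta)$, this reads
\[
\frac{\abs{Q(\zeta)}^2\tilde K(\zeta)^2}{K_{n-1}(\zeta)}\le\int\abs{\tilde K(z,\zeta)}^2\,d\mu_1(z).
\]
Integrate against $W(\zeta)\,dm(\zeta)$. The right side becomes $\int\tilde K\,d\mu_1$, and the left
side becomes $(N^2/n)\int H^2/(f_nh)\,dm$. So, by \eqref{4.2},
\begin{equation}\label{4.3}
\int U\,dm\le1+C(\delta+k/n),\qquad\text{where }U=\frac{H^2}{f_nh}.
\end{equation}

\smallskip
\emph{Step 2: $h$ is not large.} Let $\Lambda\ge20$. With $Y$ and $M$ from Lemma~\ref{L2.3}, put
\[
\chi=\min\Bigl\{1,\Bigl(2-\frac M{\Lambda n}\Bigr)_+\Bigr\},\qquad\psi=\chi\min\{h,9\}.
\]
Since $\chi$ vanishes near any zero of $Q$ on $\partial\bbD$, the function $\psi$ is Lipschitz. We
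have $\abs{\partial\chi}\le8\Lambda n\,\mathbf 1_{\{M>\Lambda n\}}$ and
$\abs{\partial\log h}\le\abs p+2Y$. Also, $Y\le2\Lambda n$ where $\chi\ne0$. Hence \eqref{2.7} and
\eqref{2.8} give
\[
\norm{\partial\psi}_2^2\le C\Lambda n^2E.
\]
Since $\psi\le h$, we have $\int\psi\,d\mu_1/W\le\int\abs{\varphi_n}^2\,d\mu=1$. So, by \eqref{2.2},
\[
\int\psi\,dm\le1+9\delta+t^{-1}\delta^{1/2}\norm{\partial\psi}_2\le1+9\delta+C(\Lambda\delta E)^{1/2}.
\]
Now $\psi=\min\{h,9\}$ off $\{M>\Lambda n\}$, and
$(\Lambda\delta E)^{1/2}\le\Lambda^2\delta+E/\Lambda$. Using \eqref{2.8} again,
\begin{equation}\label{4.4}
\int\min\{h,9\}\,dm\le1+C\Lambda^2\delta+CE/\Lambda.
\end{equation}

\smallskip
\emph{Step 3: combining the bounds.} Let $V=(h^{1/2}-f_n^{1/4})^2$. By the arithmetic-geometric mean
inequality,
\[
U+h+2\sqrt{f_n}-V\ge2U^{1/2}f_n^{1/4}+2h^{1/2}f_n^{1/4}\ge4(Uhf_n)^{1/4}=4\sqrt H.
\]
It follows that
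\begin{equation}\label{4.5}
4\min\{\sqrt H,2\}+\min\{V,1\}\le U+\min\{h,9\}+2\sqrt{f_n}
\end{equation}
where $h\le9$. Where $h>9$, \eqref{4.5} holds because its left side is at most $9$. Since
$\int H\,dm=1$ and $(y-2)_+\le(y-1)^2$, \eqref{4.2} gives $\int\min\{\sqrt H,2\}\,dm\ge1-C\delta$.
Recall that $2\int\sqrt{f_n}\,dm=2-\tau_n$. Integrating \eqref{4.5} and using \eqref{4.3} and
\eqref{4.4}, we find
\[
\tau_n+\int\min\{V,1\}\,dm\le C(\Lambda^2\delta+k/n+E/\Lambda).
\]
Here $C$ does not depend on $\Lambda$. Taking $\Lambda=\max\{20,2C\}$, we conclude that
\begin{equation}\label{4.6}
\tau_n+\int\min\{V,1\}\,dm\le C(\delta+k/n),
\end{equation}
which contains \eqref{4.1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Take $Q=1$ above. Then \eqref{2.5} gives \eqref{1.5}, and \eqref{2.7} gives
$\int\min\{1,\abs{X_n/n}^2\}\,dm\le C\delta(n)$. For $y>0$, let $\rho(y)=\min\{1,\abs{y-1}\}$. This is
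comparable to $\min\{1,\abs{\log y}\}$, so $\rho(xy)\le C(\rho(x)+\rho(y))$. Since
$\abs{\sqrt h-1}\le V^{1/2}+\abs{\sqrt{f_n}-1}$, \eqref{4.6} implies $\norm{\rho(h)}_2^2\le C\delta(n)$.
Here $h=\abs{\varphi_n}^2w_{\eta n}$, and Lemma~\ref{L2.1}(b),(c) allows us to replace $w_{\eta n}$ by
$w_n$. This proves the upper bound in \eqref{1.6}.

For the lower bound, now let $h=\abs{\varphi_n}^2w_n$, and let $G$ be the integrand in \eqref{1.4}.
From $\partial^2w_n\le n^2w_n$, we get $\partial p_n\le n^2$, so we can take $p_n(\theta)-n^2\theta$ to
be nonincreasing. Suppose that $\abs{p_n(\theta)}>\veps n$, where $0<\veps<1$, and that
$\theta\notin\Omega_n(1,1)$. Then $\theta$ is an endpoint of an interval $J$ of length $\veps/(2n)$ on
which $p_n$ has one sign and $\abs{p_n}\ge\veps n/2$. On $J$, we have $\abs{X_n}\le n$, and so
$\abs{X_n/n}^2\le G$.

Let $\gamma$ be the mean of $G$ over $J$. Pick $x$ in the first third of $J$ and $y$ in the last third
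with $G(x),G(y)\le3\gamma$. If $\gamma\le1/12$, then by \eqref{2.3},
\[
\frac{\veps^2}{12}\le\Bigl|\int_x^yp_n\,d\theta\Bigr|
\le\abs{\log h(x)}+\abs{\log h(y)}+2\int_J\abs{X_n}\,d\theta\le8\gamma^{1/2}.
\]
So in every case $\gamma\ge c\veps^4$. The Hardy--Littlewood weak type inequality, Lemma~\ref{L2.4},
and \eqref{2.6} now give $m(\{\abs{p_n}>\veps n\})\le C\Delta_n\veps^{-4}$. By Lemma~\ref{L2.1}(a),
\[
\delta(n)\le\int_0^12\veps\min\{1,C\Delta_n\veps^{-4}\}\,d\veps\le C\Delta_n^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1.2}]
For the first bound, note that $w_nK_{n-1}/n$ is the product of $f_n$ and $\abs{\varphi_n}^2w_n$, and
that $\norm{\rho(f_n)}_2^2\le C\tau_n$. For the second, \eqref{2.4} gives
$\int_{\theta_j}^{\theta_{j+1}}f_n\,d\theta=2\pi/n$. So the sum is at most $2\pi\norm{f_n-1}_1$.
\end{proof}

\begin{example}\label{E4.2}
Let $d\mu=(1+2a\cos N\theta)\,dm$ with $0<a\le\frac14$. Then
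\[
w_n=1+\frac{2an^2}{n^2+N^2}\cos N\theta.
\]
If $N=n$, then $\alpha_{n-1}=a$ and $\delta(n)\asymp a^2$. By \eqref{2.5} and \eqref{2.6},
$\abs{\alpha_{n-1}}^2\asymp\Delta_n\asymp\delta(n)$. If instead $N>n$ and $a=\frac14$, then
$\varphi_n=z^n$ and $\Delta_n\asymp(n/N)^4\asymp\delta(n)^2$. \qed
\end{example}

\section{Normality Implies Flatness}\label{s5}

To recover information on $\mu$ from its polynomials, we show that weak normality makes
$d\nu_n=\abs{\varphi_n}^2\,d\mu$ close to $dm$ already at scale $1/n$.

\begin{lemma}\label{L5.1}
Let $\mu$ be weakly normal.

{\rm(a)} For each integer $L\ge2$, $\abs{\varphi_n/\varphi_{Ln}}^2\to1$ in $L^1(dm)$.

{\rm(b)} For each $A$, $\norm{\Psi*(\nu_n-m)}_1\to0$, uniformly over all $\Psi$ with $L^1(\bbR)$ norm
at most $A$ and total variation at most $An$.
\end{lemma}

\begin{proof}
(a) Let $q=\abs{\varphi_n/\varphi_{Ln}}^2$. Fix $R\ge1$, let $n>R$ and $r=1-R/n$, and let
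$\mathcal P_r$ denote the Poisson integral at radius $r$. Lemma~\ref{L2.2}(b) applies to $h=q$ with
$W=\abs{\varphi_{Ln}}^{-2}$. Hence
\[
\mathcal P_rq(z)=\Real F(rz)\ge1-2\abs{\omega(rz)}\ge1-2\abs{b_n(rz)}.
\]
By \eqref{2.4}, $b_n=b_n(1-f_n)+zb_n'/n$ on $\partial\bbD$. Apply $\mathcal P_r$ and use
$\abs{b_n'(rz)}\le1/(1-r)$ to get
\[
\int\abs{b_n(rz)}\,dm\le\norm{f_n-1}_1+1/R.
\]
Now use \eqref{2.3} and Lemma~\ref{L2.4} for both $n$ and $Ln$, with $\veps$ small. For $\theta$
outside a set of measure $o(1)$, they give $q(\theta+x)\le(1+1/R)q(\theta)$ for all
$\abs x\le R^2/n$. The Poisson kernel has mass at most $C/R$ outside this range of $x$. So, off that
set, $\mathcal P_rq\le q+T$ with $T\ge0$ and $\norm T_1\le C/R$. Therefore,
$\limsup\int(1-q)_+\,dm\le C/R$. Since $R$ is arbitrary and $\int q\,dm=1$, (a) follows.

(b) The measure $\nu_n-q\,m$ has total variation at most $2$, and it annihilates trigonometric
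polynomials of degree $(L-1)n$. By Jackson's theorem in $L^1$, the periodization of $\Psi$ is within
$CA/L$ of such a polynomial. So
\[
\norm{\Psi*(\nu_n-m)}_1\le CA/L+A\norm{q-1}_1.
\]
Let $n\to\infty$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
Sufficiency follows from Theorem~\ref{T4.1} and \eqref{2.10}. Conversely, let $\mu$ be weakly normal.
Fix $L$ and let $k=\lceil n/L\rceil$. Lemma~\ref{L5.1}(b) gives $e_n*\nu_k\to1$ and
$n^{-1}\partial e_n*\nu_k\to0$ in $L^1$. Their ratio is bounded by $1$ in modulus and tends to zero in
measure. By Lemma~\ref{L2.1}(a), $\delta(n;\abs{\varphi_k}^2\mu)\to0$. Now let $L$ tend to infinity
slowly enough with $n$, and take $Q_n=\varphi_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.4}]
Flat measures are weakly normal by \eqref{1.6}.

Let $\mu$ be normal, so that $\norm{X_n/n}_2\to0$ by \eqref{1.2}. Put $g=\abs{\varphi_n}^2$ and
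\[
\veps_n(\theta)=\sup_{x\ne\theta}\frac{\abs{\log g(\theta)-\log g(x)}}{n\abs{\theta-x}}.
\]
By \eqref{2.3} and the maximal theorem, $\veps_n\to0$ in $L^2$. Where $\veps_n(\theta)\le\frac14$,
convexity gives $\abs{g(\theta)/g(x)-1}\le4\veps_n(\theta)e^{n\abs{\theta-x}/4}$ for all real $x$. So at
such points, for $\Psi=e_n$ or $\Psi=\partial e_n/n$,
\[
\abs{g\cdot(\Psi*\mu)-\Psi*\nu_n}\le4\veps_n\cdot\bigl((e_ne^{n\abs\cdot/4})*\nu_n\bigr).
\]
The last convolution has $L^1$ norm $4/3$, so the right side tends to zero in measure. By
Lemma~\ref{L5.1}(b), $gw_n\to1$ and $g\,\partial w_n/n\to0$ in measure. Thus $p_n/n\to0$ in measure,
and so $\delta(n)\to0$. Lemma~\ref{L2.1}(b) handles nonintegral $t$, so $\mu$ is flat.

Next, let $\mu$ be weakly normal and obey \eqref{1.7}. Fix $\veps\in(0,1)$, and let $\chi$ be the
Fej\'er mean of degree $n$ of the indicator of $\Omega_n(\veps,1)$. Then $0\le\chi\le1$ and
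$\norm\chi_2\to0$. Also, $\chi\ge c$ on $\{\abs{X_n}>\veps n\}$. By the classical Bernstein inequalities,
$\chi^2+(\partial\chi/n)^2$ is bounded by $2$ and tends to zero in $L^1$. It has degree at most $2n$, so
Lemma~\ref{L5.1}(a) gives
\[
\norm{\chi\varphi_n^*}^2+n^{-2}\norm{(\partial\chi)\varphi_n^*}^2
=\int\bigl(\chi^2+(\partial\chi/n)^2\bigr)\Bigl|\frac{\varphi_n}{\varphi_{3n}}\Bigr|^2dm\to0.
\]
By \eqref{1.7} for $z^n\chi\varphi_n^*$, we have
$\norm{\partial(\chi\varphi_n^*)}\le(3B+1)n\norm{\chi\varphi_n^*}$. Hence
$\norm{\chi\,\partial\varphi_n^*}=o(n)$. Since $\abs{\partial\varphi_n^*}=\abs{X_n\varphi_n}$,
\[
\norm{\partial\varphi_n^*}^2\le\veps^2n^2+c^{-2}\norm{\chi\,\partial\varphi_n^*}^2=(\veps^2+o(1))n^2.
\]
As $\veps$ is arbitrary, $\mu$ is normal by \eqref{1.2}.

Finally, \eqref{1.7} now gives $\norm{\partial^j\varphi_n^*}=o(n^j)$ for all $j\ge1$. Differentiating
$\varphi_n=z^n\overline{\varphi_n^*}$, we get $\norm{(-i\partial)^j\varphi_n-n^j\varphi_n}=o(n^j)$. Since
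$z^j(d/dz)^j$ is a monic polynomial of degree $j$ in $-i\partial$, \eqref{1.8} follows.
\end{proof}

\section{Doubling Measures}\label{s6}

For any measure, flatness lies between two modes of convergence of the ratios \eqref{1.9}. We set
$r_s=\infty$ when the denominator vanishes.

\begin{proposition}\label{P6.1}
{\rm(a)} If $\norm{\log r_s}_1\to0$ as $s\downarrow0$, then $\mu$ is flat.

{\rm(b)} If $\mu$ is weakly normal, then $r_s\to1$ in measure.
\end{proposition}

\begin{proof}
(a) Let $s=1/t$ and $v(\theta)=\log\mu((\theta-s,\theta))$, so that
$v(\theta+s)-v(\theta)=\log r_s(\theta)$. Apply the maximal ergodic inequality to the rotations by
$\pm s$. Outside a set of measure $C\norm{\log r_s}_1$, it gives
$\abs{v(\theta+js)-v(\theta)}\le\abs j/2$ for all $j\in\bbZ$. For almost every such $\theta$ and all
$y>0$, it follows that $\mu((\theta-ys,\theta+ys))\le Ce^{y/2}e^{v(\theta)}$. Also,
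$w_t(\theta)\ge te^{v(\theta)}$ and
\[
\partial w_t(\theta)=\pi t^2\int_0^\infty e^{-y}
\bigl[\mu((\theta,\theta+ys))-\mu((\theta-ys,\theta))\bigr]\,dy.
\]
Hence, at these points,
\[
\abs{p_t(\theta)}/t\le C\int_0^\infty e^{-y/2}\min\{1,\abs{\log r_{ys}(\theta)}\}\,dy.
\]
The right side tends to zero in $L^1$ by dominated convergence. Since $\abs{p_t}\le t$ everywhere,
$\delta(t)\to0$.

(b) Let $n=\lceil1/s\rceil$. Apply Lemma~\ref{L5.1}(b) to $s^{-1}\mathbf 1_{(0,s)}$ and
$s^{-1}\mathbf 1_{(-s,0)}$. This shows that the ratio \eqref{1.9} for $\nu_n$ tends to $1$ in measure. By
\eqref{2.3} and Lemma~\ref{L2.4}, the oscillation of $\log\abs{\varphi_n}^2$ over
$(\theta-s,\theta+s)$ tends to zero in measure. So the ratio for $\mu$ also tends to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.5}]
Mastroianni and Totik \cite[Thm.~4.1]{MT} proved \eqref{1.7} for doubling weights, with $B$ depending
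only on the doubling constant. Convolution with a smooth probability density does not increase that
constant, so a limit gives \eqref{1.7} for doubling measures. For these, $\log r_s$ is uniformly
bounded. The first assertion thus follows from Proposition~\ref{P6.1} and Theorem~\ref{T1.4}.

Now let $\mu$ be doubling and normal, and allow constants to depend on $\mu$. Let $t=4Bn$. The doubling
condition shows that $w_n(\theta)$ and $w_t(\theta)$ are both comparable to $n\mu(I_\theta)$, where
$I_\theta=(\theta-1/n,\theta+1/n)$. By Theorem~\ref{T1.1} and Lemma~\ref{L2.1}(c), both
$h=\abs{\varphi_n}^2w_n$ and $\abs{\varphi_n}^2w_t$ tend to $1$ in measure. Taylor's series and
\eqref{1.7} give
\[
\norm{\varphi_n^*(e^{ix}\,\cdot)}\le1+\frac{\norm{(\varphi_n^*)'}}{Bn}\,e^{Bn\abs x},
\]
and so
\[
\int\abs{\varphi_n}^2w_t\,dm=\int_\bbR e_t(x)\norm{\varphi_n^*(e^{ix}\,\cdot)}^2\,dx\le1+o(1).
\]
Thus $\abs{\varphi_n}^2w_t\to1$ in $L^1$. Since $h\le C\abs{\varphi_n}^2w_t$, also $h\to1$ in $L^1$.

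Testing $\abs{P(e^{i\theta})}^2\le K_{n-1}(e^{i\theta})\norm P^2$ on a fixed high power of a Dirichlet
kernel gives the standard bound $1/K_{n-1}(e^{i\theta})\le C\mu(I_\theta)$ (see \cite{MT}). That is,
$1/h\le Cf_n$. So $\int(h+1/h)\,dm$ is bounded, and therefore $\log h\to0$ in $L^1$. The function
$D_n\varphi_n^*$ is outer, is positive at $0$, and has modulus $\sqrt h$ on the circle. Hence
$D_n(0)\varphi_n^*(0)\to1$, which is the second limit in \eqref{1.10}. The first follows from
\[
\norm{D_n\varphi_n^*-1}_{H^2}^2=\int h\,dm+1-2D_n(0)\varphi_n^*(0).\qedhere
\]
\end{proof}

\section{A Smooth Szeg\H{o} Weight That Is Not Normal}\label{s7}

Every Szeg\H{o} measure is flat. So the mass point examples of \cite[Sect.~7]{MFS} already show that
flatness alone does not imply normality. A narrow bump placed where the weight is very small has a
similar, and much stronger, effect.

\begin{theorem}\label{T7.1}
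There is a $C^\infty$ weight $w$, positive except at one point and with $\log w\in L^1$, so that for
some $c>0$ and infinitely many $n$,
\[
\sum_{k=0}^n\norm{\varphi_k'}^2\ge c\exp(2n^{1/12}).
\]
\end{theorem}

\begin{proof}
Let $x_j=4^{-j}$, $\ell_j=\exp(-x_j^{-1/4})$, and $A_j=\exp(-x_j^{-1/3})$. Fix a nonzero smooth
$\beta\ge0$ supported in $(-1,1)$. With $j_0$ large, put
\[
w(\theta)=\exp\bigl(-\abs{\sin(\theta/2)}^{-1/2}\bigr)
+\sum_{j\ge j_0}A_j\,\beta\Bigl(\frac{\theta-x_j}{\ell_j}\Bigr),\qquad\abs\theta\le\pi.
\]
Then $\log w\in L^1$. Since $\sum_jA_j\ell_j^{-a}<\infty$ for every $a$, the weight is smooth.

Let $n=x_j^{-3}$, $\zeta=e^{ix_j}$, and $P(z)=(z-\zeta)((z+\zeta)/2)^{n-1}$. Off the arc
$\abs{\theta-x_j}\le x_j/2$, we have $\abs P^2\le C\exp(-c/x_j)$. On this arc, the first term of $w$ is
at most $\exp(-x_j^{-1/2})$, and only the $j$th bump is present. On the support of that bump,
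$\abs P\le\ell_j$, and $\abs{P'}\ge\frac12$ because $n\ell_j\to0$. So, for large $j$,
\[
\norm P^2\le CA_j\ell_j^3,\qquad\norm{P'}^2\ge cA_j\ell_j.
\]
Expanding $P$ in the $\varphi_k$ gives $\norm{P'}^2\le\norm P^2\sum_{k\le n}\norm{\varphi_k'}^2$. Since
$\ell_j^{-2}=\exp(2n^{1/12})$, the theorem follows.
\end{proof}

\begin{remark}
Theorem~5.1 of \cite{MFS} asserts that every bounded Szeg\H{o} weight is normal. Its proof uses
convergence of the reflected polynomials in $L^2(dm)$, whereas the Szeg\H{o} condition gives
convergence only in $L^2(w\,dm)$. That proof is valid if $w$ is also bounded away from zero. The
application made there to Jacobi-type weights remains correct, since those weights are doubling.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BD} R.~Bessonov and S.~Denisov, \emph{Zero sets, entropy, and pointwise asymptotics of
orthogonal polynomials}, J. Funct. Anal. \textbf{280} (2021), 109002.

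\bibitem{BN} R.~Bessonov and A.~Nicolau, \emph{From local to global asymptotic behaviour of orthogonal
polynomials}, arXiv:2606.04640.

\bibitem{BT} A.~Bondarenko and S.~Tikhonov, \emph{Bernstein inequalities with nondoubling weights},
J. Eur. Math. Soc. \textbf{19} (2017), 67--106.

\bibitem{Car60} L.~Carleson, \emph{A representation formula for the Dirichlet integral}, Math. Z.
\textbf{73} (1960), 190--196.

\bibitem{Car67} L.~Carleson, \emph{On mappings, conformal at the boundary}, J. Analyse Math.
\textbf{19} (1967), 1--13.

\bibitem{ELW} B.~Eichinger, M.~Luki\'c, and H.~Woracek, \emph{Necessary and sufficient conditions for
universality limits}, arXiv:2409.18045.

\bibitem{Gar} J.~B.~Garnett, \emph{Bounded Analytic Functions}, Academic Press, New York, 1981.

\bibitem{GK} L.~Golinskii and S.~Khrushchev, \emph{Ces\`aro asymptotics for orthogonal polynomials on
the unit circle and classes of measures}, J. Approx. Theory \textbf{115} (2002), 187--237.

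\bibitem{Kh1} S.~Khrushchev, \emph{Schur's algorithm, orthogonal polynomials, and convergence of Wall's
continued fractions in $L^2(\mathbb T)$}, J. Approx. Theory \textbf{108} (2001), 161--248.

\bibitem{Kh2} S.~Khrushchev, \emph{A singular Riesz product in the Nevai class and inner functions with
the Schur parameters in $\cap_{p>2}\ell^p$}, J. Approx. Theory \textbf{108} (2001), 249--255.

\bibitem{Lub91} D.~S.~Lubinsky, \emph{Singularly continuous measures in Nevai's class $M$}, Proc. Amer.
Math. Soc. \textbf{111} (1991), 413--420.

\bibitem{Lub12} D.~S.~Lubinsky, \emph{Bulk universality holds in measure for compactly supported
measures}, J. Anal. Math. \textbf{116} (2012), 219--253.

\bibitem{MFS} A.~Mart\'{\i}nez-Finkelshtein and B.~Simon, \emph{Asymptotics of the $L^2$ norm of
derivatives of OPUC}, J. Approx. Theory \textbf{163} (2011), 747--773; arXiv:1006.0900.

\bibitem{MT} G.~Mastroianni and V.~Totik, \emph{Weighted polynomial inequalities with doubling and
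$A_\infty$ weights}, Constr. Approx. \textbf{16} (2000), 37--71.

\bibitem{MNT85} A.~M\'at\'e, P.~Nevai, and V.~Totik, \emph{Asymptotics for the ratio of leading
coefficients of orthonormal polynomials on the unit circle}, Constr. Approx. \textbf{1} (1985), 63--69.

\bibitem{MNT87} A.~M\'at\'e, P.~Nevai, and V.~Totik, \emph{Strong and weak convergence of orthogonal
polynomials}, Amer. J. Math. \textbf{109} (1987), 239--281.

\bibitem{Rak} E.~A.~Rakhmanov, \emph{On the asymptotics of the ratio of orthogonal polynomials, II},
Math. USSR-Sb. \textbf{46} (1983), 105--117.

\bibitem{OPUC} B.~Simon, \emph{Orthogonal Polynomials on the Unit Circle, Parts 1 and 2}, Amer. Math.
Soc. Colloq. Publ. \textbf{54}, Providence, RI, 2005.

\bibitem{Tot} V.~Totik, \emph{Orthogonal polynomials with ratio asymptotics}, Proc. Amer. Math. Soc.
\textbf{114} (1992), 491--495.

\end{thebibliography}
\end{document}
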